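\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{introconjecture}{Conjecture}
\newtheorem*{introremark}{Remark}
\newtheorem{introtheorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}\newcommand{\D}{\mathcal D}\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}\newcommand{\cZ}{\mathcal Z}\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}\newcommand{\ft}{\mathfrak t}
\newcommand{\Db}{\mathsf{D^b}}\newcommand{\tS}{\widetilde\Sigma}
\newcommand{\gm}{\mathbb G_m}\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ch}{Ch}
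\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Stokes decompositions for Fano zero loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Dubrovin type conjecture of Sanda and Shamoto for Fano zero loci of sums of minuscule bundles on flag varieties of any Lie type, and for Fano complete intersections of ample divisors in toric varieties. The derived category of such a variety has a semi-orthogonal decomposition which the Gamma class carries to the Stokes decomposition of its entire cohomology. We build the decomposition from windows at large equivariant parameters and bring it to the non-equivariant limit by a Hartogs argument.
\end{abstract}
\keywords{Derived categories, quantum cohomology, Gamma conjectures}
\maketitle

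\section*{Introduction}

A Fano manifold $X$ can be taken apart in two ways. Its derived category has semi-orthogonal decompositions, and its cohomology splits according to the eigenvalues of quantum multiplication by $c_1=c_1(X)$. One construction uses sheaves and the other counts rational curves. Dubrovin \cite{Dub} predicted that they agree when quantum cohomology is semisimple, and Galkin, Golyshev and Iritani \cite{GGI} made the comparison precise using the Gamma class.

Most Fano manifolds do not have semisimple quantum cohomology, and the general statement is due to Sanda and Shamoto \cite{SS}. Let $\mathrm{Gr}$ be the grading operator and $L$ the standard fundamental solution. The flat sections of the quantum connection $d-(z^{-1}c_1{\star}-\mathrm{Gr})\,dz/z$ are
\[ s_\gamma(z)=L(0,z)z^{-\mathrm{Gr}}z^{c_1}\gamma,\qquad\gamma\in H^*(X,\C). \]
Fix $\theta\in\R$ such that $\im(e^{-i\theta}u)$ separates the eigenvalues $u$ of $c_1\star$. Let $H_u$ be the space of $\gamma$ for which $e^{u/z}s_\gamma$ has moderate growth as $z\to0$ with $|\arg z-\theta|\le\pi/2$. The connection is of exponential type \cite{Che}, so $H^*(X)=\bigoplus H_u$, and this splits the filtration by growth along each ray of the sector \cite[\S2.1]{SS}. On the other side, a semi-orthogonal component $\A\subset\Db(X)$ has Hochschild homology $H^*(\A)\subset H^*(X)$. This is the image of the correspondence induced by its projection kernel, normalized to be compatible with $\Ch=\sum(2\pi i)^k\mathrm{ch}_k$.

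\begin{introconjecture}[Sanda--Shamoto]
There is a semi-orthogonal decomposition $\Db(X)=\langle\A_u\rangle$, ordered by decreasing $\im(e^{-i\theta}u)$, such that $\widehat\Gamma_X\cup H^*(\A_u)=H_u$ for every eigenvalue $u$.
\end{introconjecture}

Sanda and Shamoto proved this for complete intersections of index at least two in projective space. The semisimple case has been treated for Grassmannians \cite{GGI}, toric Fano manifolds \cite{FZ,Wue}, quadrics \cite{HK} and Milnor hypersurfaces \cite{HKLS}. Many other Fano manifolds arise as zero loci in flag varieties. Their eigenvalues can be computed \cite{ACG}, but there has been no general construction of the categories $\A_u$. We provide one.

Call a homogeneous bundle on a flag variety \emph{minuscule} if it is induced from an irreducible representation of the Levi subgroup whose weights form a single Weyl orbit. Line bundles are minuscule, as are all twists of $\bigwedge^a\mathcal U^\vee\otimes\bigwedge^b\mathcal Q$ on a Grassmannian.

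\begin{introtheorem}\label{thm:main}
Let $\E$ be a vector bundle on a smooth projective complex variety $Y$, with $-K_Y-\det\E$ ample. Assume that either
\begin{enumerate}
\item $Y$ is a flag variety of a semisimple group and $\E$ is a direct sum of globally generated minuscule bundles, or
\item $Y$ is toric and $\E$ is a direct sum of ample line bundles.
\end{enumerate}
Then the conjecture holds for every smooth zero locus $X\subset Y$, of the expected dimension, of a section of $\E$.
\end{introtheorem}

There is no condition on the index, the Picard rank or the Lie type, and classes which do not come from $Y$ are included. Examples are ordinary Gushel--Mukai varieties, hyperplane sections of $\mathrm{Gr}(3,10)$, and K\"uchle fourfolds of type c5.

Although $X$ may have no automorphisms, the bundle $P=\mathbb P(\E^\vee\oplus\cO)$ has a torus action with finitely many fixed points and invariant curves. Most of the work concerns such varieties. The following is stated precisely as Theorem~\ref{thm:P}.

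\begin{introtheorem}\label{thm:intro2}
The equivariant derived category of $P$ has decompositions indexed by the eigenvalues of $c_1\star_\tau$. They vary continuously with the K\"ahler parameter $\tau$, their monodromy is tensor product with a line bundle, and they control the growth of equivariant flat sections.
\end{introtheorem}

We use a torus of rank two. For large equivariant parameters, windows \cite{HL} produce the required objects. They are categorical stable envelopes in the sense of Halpern-Leistner, Maulik and Okounkov (see \cite{Oko}), and we control them by their Newton polygons, as is done for $K$-theoretic stable envelopes. This yields decompositions near a large sphere in $\C^2$. Mutation continues them into the ball, away from a discriminant. No monodromy appears, because in two complex dimensions every loop can be pushed back to the sphere. Finally, the monodromy in $\tau$ lets us pass to the universal zero locus, whose algebra of correspondences sees all of $H^*(X)$.

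\begin{introremark}
The minuscule hypothesis only serves to make the number of invariant curves in $P$ finite. It excludes bundles such as $\mathrm{Sym}^3\mathcal U^\vee$, about which we make no claim.
\end{introremark}

\section{Notation and Conventions}

We work over $\C$. Put $h_\psi(v)=\re(e^{-i\psi}v)$. For a function $f$ on the universal cover of a punctured disc, let
\[ \gr_\psi f=\limsup|z|\log\|f(z)\|\qquad(z\to0,\ \arg z=\psi). \]
A function of $\psi$ is \emph{convex} if, whenever it is bounded above by some $h_\psi(v)$ at both ends of an interval of length less than $\pi$, it is so bounded on the interval. By Phragm\'en--Lindel\"of, $\gr_\psi f$ is convex when $f$ is holomorphic and of exponential type in $1/z$.

Until Section~\ref{sec:zero}, $P$ is a Fano manifold with an action of $T=\gm^2$. We assume that the fixed points are isolated, that the weights $\alpha$ of each $T_pP$ are pairwise independent, and that some ample equivariant class $D$ has distinct restrictions $D_p$ to the fixed points. Each $\alpha$ is tangent to an invariant curve $C\cong\mathbb P^1$ from $p$ to another fixed point $p'$. The lines $\ker\alpha\subset\ft=\mathrm{Lie}\,T$ are the \emph{walls}. We write $\Lambda$ for the character lattice and $\lambda\in\ft$ for the equivariant parameter, abbreviate $\alpha(\lambda)$ to $\alpha$, and put $\D=\Db([P/T])$.

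\subsection{Stokes filtrations}
Call $\phi$ \emph{generic} for a finite set $V\subset\C$ if $h_\phi$ is injective on $V$.

\begin{defn}
A \emph{Stokes filtration} with exponents $V$ is a family of subcategories $\A^\psi_{\le t}\subset\D$, for $\psi,t\in\R$, with the following property. For each $\phi$ there is a semi-orthogonal decomposition of $\D$ into admissible subcategories $\A^\phi_v$, $v\in V$, such that $\Hom(\A_v^\phi,\A^\phi_{v'})=0$ if $h_\psi(v)<h_\psi(v')$ for $\psi$ slightly less than $\phi$, and
\begin{equation}\label{eq:stokes}
\A^\psi_{\le t}=\langle\A^\phi_v:h_\psi(v)\le t\rangle
\end{equation}
for $\psi$ near $\phi$. A family of these is \emph{continuous} if $V$ varies continuously, possibly with collisions, and $\A^\psi_{\le t}$ is locally constant where $t\notin h_\psi(V)$.
\end{defn}

\begin{lem}\label{lem:braid}
\begin{enumerate}
\item For generic $\phi$, each decomposition as above comes from a unique Stokes filtration, and \eqref{eq:stokes} holds for $\psi\in[\phi,\phi+\pi]$.
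\item Stokes filtrations form a covering space of the space of sets $V$ of a given cardinality.
\item If $V$ varies continuously over a complex manifold, a continuous family on the complement of a hypersurface extends uniquely across it.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\D$ has a Serre functor, the braid group acts on admissible decompositions \cite{BK}. As $\phi$ passes a non-generic value, \eqref{eq:stokes} prescribes the mutation reversing each string of points of equal height. Within a half-turn no pair is reversed twice. The total mutation is thus a positive permutation braid, whose filtration is generated by the original components. This gives (1). For (2), keep the decomposition at one generic $\phi$ fixed and apply (1) repeatedly. For (3), take $\phi$ generic for the limiting $V$ and group the components of nearby decompositions by their limits. The result is constant because a hypersurface does not locally disconnect.
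\end{proof}

\subsection{Central charges}
Let $L(\tau,z)$, $\tau\in H^2_T(P)$, be the equivariant fundamental solution, with Novikov variables set to $1$. Define $J_p$ by $(L(\tau,-z)^{-1}\gamma)|_p=e^{-\tau_p/z}J_p(\gamma)$. For $M\in\D$ put
\begin{equation}\label{eq:Z}
\cZ_M(\gamma)=\sum_p\Ch(M|_p)\,\cZ_p(\gamma),\qquad \cZ_p(\gamma)=e^{-\tau_p/z}J_p(\gamma)\prod_{\alpha\in T_pP}z^{\alpha/z}\Gamma(\alpha/z),
\end{equation}
where a weight $\chi$ contributes $e^{2\pi i\chi/z}$ to $\Ch$. These are functions of $(\lambda,z)$. Up to a power of $z$, the value $\cZ_M(\gamma)(zc,z)$ is the pairing of a homogeneous $\gamma$ with $L(\tau-c_1\log z,1)\widehat\Gamma\Ch(M)$ at equivariant parameter $c$. We use three known facts.

\begin{enumerate}
\item[(Z1)] For a divisor class $D'$ we have $-z\partial_{D'}J_p(\gamma)=J_p(D'\star\gamma-D'_p\gamma)$. For $\gamma$ of complex degree $k$ we have $(z\partial_z+\lambda\partial_\lambda)\cZ_p(\gamma)=\cZ_p(z^{-1}c_1\star\gamma+k\gamma)$.
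\item[(Z2)] For each cocharacter $k$ there is a shift operator $\mathbb S_k$ on $H_T^*(P)[z]$ with $\cZ_p(\mathbb S_k\gamma)(\lambda,z)=\cZ_p(\gamma)(\lambda+kz,z)$ \cite[Theorem 3.14]{Iri}. It is a finite sum since $P$ is Fano.
\item[(Z3)] The coefficient of $e^{\tau\cdot d}$ in $J_p$ is rational in $(\lambda,z)$. Apart from $z=0$ it has only simple poles, along $jz=\alpha$ with $j\ge1$ and $d-j[C]$ effective. The residue of $J_p$ at $z=\alpha$ is $\alpha^{-1}e^{\tau\cdot C}e_CJ_{p'}|_{z=\alpha}$. Here $e_C(\lambda)$ restricts on $\alpha=0$ to $\prod\alpha_i^{-a_i}$, where the normal bundle of $C$ is a sum of line bundles of degrees $a_i$ and weights $\alpha_i$ at $p$. This is Givental's recursion \cite{Giv}. These poles cancel against those of the Gamma factors, so $\cZ_M$ is entire in $\lambda$; see \cite{Mil}.
\end{enumerate}

\begin{thm}\label{thm:P}
Let $\tau_0\in H^2_T(P)$, let $\cL$ be an equivariant line bundle, and put $\tau=\tau_0+wc_1(\cL)$ for $|\re w|<1$. There is a continuous family of Stokes filtrations of $\D$ with exponents $-\Spec(c_1\star_\tau)$, taken at $\lambda=0$, such that:
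\begin{enumerate}
\item each is invariant under twisting by $\Lambda$, and $w\mapsto w+2\pi i$ acts by $\otimes\cL$;
\item if $M\in\A^\psi_{\le t}$ and $|c|\le1$, then $\gr_\psi\cZ_M(\gamma)(zc,z)\le t$ for all $\gamma$.
\end{enumerate}
\end{thm}

Replacing $\tau$ by $\tau-Rc_1$ only rescales $z$, $\lambda$ and the eigenvalues. We make this replacement, with $R\gg0$, and $o(1)$ refers to $R\to\infty$. We usually suppress $w$. All estimates are uniform in it, since it is bounded modulo $2\pi i$. The \emph{shell} is the region $\frac12<|\lambda|<2$.

\section{The spectral surface}

\subsection{The sheets}
On a compact set disjoint from the walls, quantum cohomology is a small deformation of $H^*_T(P)$. So it has one idempotent $\varepsilon_p$ for each fixed point. Write $\gamma_{(p)}$ for the eigenvalue of $\gamma\star$ on $\varepsilon_p$. Let $F_p=\sum_{d\ne0}f_{p,d}(\lambda)e^{\tau\cdot d}=O(e^{-R})$ solve $\partial_DF_p=D_p-D_{(p)}$, and put
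\[ \Phi_p=-\tau_p+\sum_{\alpha\in T_pP}(\alpha\log\alpha-\alpha)+F_p. \]
We need the following form of Givental's asymptotics; compare \cite{Giv,Mil}.

\begin{lem}\label{lem:wkb}
Suppose that the differences $D_p-D_{p'}$, $p\neq p'$, are bounded away from the real line $\R z$. For $R\gg0$ and $z\to0$ we have $J_p(\gamma)=e^{F_p/z}(r\gamma_{(p)}+O(z))$, with $r(\lambda,\tau,z)$ holomorphic and $|r-1|<\frac12$.
\end{lem}
\begin{proof}
Replace $\tau$ by $\tau+D\log y$ and set $r_{p'}=e^{-F_p/z}J_p(\varepsilon_{p'})$. By (Z1),
\[ (zy\partial_y+D_{(p')}-D_{(p)})r_{p'}=z(Br)_{p'},\qquad r_{p'}|_{y=0}=\delta_{pp'}, \]
where $B$ is the matrix of $y\partial_y$ on the idempotents. Both $B$ and $D_{(p')}-D_{p'}$ vanish at $y=0$ and are $o(1)$ on $|y|\le2$. For $p'\ne p$ the numbers $zn+D_{p'}-D_p$ are bounded away from zero. For $p'=p$ we cancel $z$. The system is then a contraction on power series in $y$ with summable coefficients. It gives $r_p=1+o(1)$ and $r_{p'}=O(z)$.
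\end{proof}

Let $\Sigma$ be the normalization of $\Spec(H_T^*(P),\star_\tau)$, a surface finite over $\ft$. By (Z2) and Lemma~\ref{lem:wkb}, $\mathbb S_k|_{z=0}$ is multiplication by a function $S_k$ on $\Sigma$ which equals $e^{\partial_k\Phi_p}$ on the sheet $p$. In particular $S_kS_l=S_{k+l}$. By (Z1), the function $W=-c_1$ equals $\Phi_p-\lambda\partial_\lambda\Phi_p$ there. Let $\tS\to\Sigma$ be the cover on which $\ell=\log S\in\ft^*$ is defined. A character $\chi$ acts on it by $\ell\mapsto\ell+2\pi i\chi$. The function
\[ u=W+\ell(\lambda)\quad\text{satisfies}\quad du=\ell(d\lambda), \]
and its branches away from the walls are the $\Phi_p+2\pi i\chi$.

\subsection{The walls}
Let $\xi$ be a primitive cocharacter spanning a wall. The components $Z$ of $P^\xi$ are points and invariant curves. Lifting idempotents, we see that $\Sigma$ is a disjoint union of pieces $\Sigma_Z$ over a neighborhood of the wall in the shell, independent of $R$. If $Z=\{p\}$, then $\Sigma_Z$ is unramified and $F_p=o(1)$ extends across the wall.

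Let $Z=C$, with weight $\alpha$ at $p$. Write $\lambda=\zeta\xi+x\xi'$ with $\xi'$ rational and $x=\alpha(\lambda)$. Fix branches of the $\log\alpha_i$, and use matching branches at $p'$. Let $\Psi$ be the first order Taylor polynomial in $x$ of $-\tau_p+\sum(\alpha_i\log\alpha_i-\alpha_i)$, and put $\log q_C=\tau\cdot C-\sum a_i\log\alpha_i|_{x=0}$.

\begin{lem}\label{lem:wall}
Locally in $\zeta$, the sheets $\Phi_p$ and $\Phi_{p'}$ lie on one component of $\tS$ over $\Sigma_C$. It has coordinates $(\zeta,s)$ in which
\[ u=\Psi+xs-g(s),\qquad x=g'(s),\qquad g(s)=g_0+g_+(e^s)+g_-(q_Ce^{-s}). \]
Here $g_0=o(1)$, and $g_\pm$ are uniformly bounded on a fixed disc, with $g_\pm(0)=0$ and $g_\pm'(0)=1+o(1)$. The two sheets are $s\approx\log x$ and $s\approx\log q_C-\log(-x)$. The ramification over $\ft$ is simple.
\end{lem}
\begin{proof}
Fix $\zeta$ and a small disc $|x|\le\rho$. The discriminant of $D\star$ on the two sheets tends to a multiple of $x^2$. So $\Sigma_C$ over the disc is an annulus with two simple branch points, or a pair of discs. Put $s=\ell(\xi')-\partial_x\Psi$. On the two boundary circles it is $\log x+O(\rho)$ and, up to an imaginary constant, $\log q_C-\log(-x)+O(\rho)$. As $ds$ has a non-zero period, we have an annulus, and $e^s$ is a coordinate on it by the argument principle.

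The function $g=\Psi+xs-u$ satisfies $dg=x\,ds$. Near the first circle it is single-valued and equals $x+O(x^2)+o(1)$. Integrating the Laurent series of the bounded function $x$ gives the stated form, with $g_0=o(1)$ and $g_+'(0)=1+o(1)$.

To find $g'_-(0)$, expand $z\log J_p(1)$ in powers of $e^{-R}$. Its value at $z=0$ is $F_p$. By (Z3), the terms of order less than $c_1\cdot C$ are regular at $x=z=0$. The next term is $(z-x)^{-1}$ times a regular function with value $q_C$ there. Hence, on the first circle,
\[ \frac1{2\pi i}\oint x^2ds=\frac2{2\pi i}\oint F_p\,dx=-2q_C(1+o(1)). \]
The Laurent series gives $-2q_C(g_+'(0)g_-'(0)+o(1))$ for the left side, so $g_-'(0)=1+o(1)$. Finally, the other end of the annulus is a sheet $\Phi_{p'}+2\pi i\chi$. There $g$ is small and $x\approx-q_Ce^{-s}$. This forces $\chi(\xi)=0$ and $\chi(\xi')\in\Z$, so $\chi\in\Z\alpha$ is absorbed in the branch of $\log(-x)$.
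\end{proof}

In particular, the $\Phi_p$ are defined wherever $|x|\ge C_0|q_C|^{1/2}$ for all curves, with $C_0$ a large constant. Let $\Phi_p^\psi$ be the branch with $|\arg\alpha-\psi|<\pi$ for all $\alpha$. Say that $\psi$ is a \emph{cut} for $\alpha$ if $e^{-i\psi}\alpha<0$. The number $h_\psi(\Phi^\psi_p)$ is continuous across cuts.

\begin{cor}\label{cor:edge}
In this region, if $\psi$ is a cut for the weight $\alpha$ of $C$ at $p$, then $h_\psi(\Phi_{p'}^\psi)>h_\psi(\Phi_p^\psi)$.
\end{cor}
\begin{proof}
For $\alpha$ bounded away from zero the difference is $R|\alpha|\,c_1\cdot C+O(1)$. For small $x=\alpha$ it is $|x|(\log|x^2/q_C|+O(1))$ by Lemma~\ref{lem:wall}.
\end{proof}

\section{Stable envelopes}

\subsection{Windows}
Let $\wt_pM$ be the set of weights of the derived fiber $M|_p$. For $0\ne\mu\in\ft_\R$, let $Z$ run over the components of the zero locus of $\mu$. Let $N_Z^+$ be the part of the normal bundle on which $\mu$ is positive, and let $\pi:S_Z\to Z$ be the Bia{\l}ynicki-Birula stratum normal to $N_Z^+$. Write $\eta_Z$ and $c_Z$ for the $\mu$-weights of $\det N_Z^+$ and $\det TP|_Z$. As $P$ is Fano, the boundary of $S_Z$ lies in the \emph{later} strata, those with $c_{Z'}>c_Z$. For rational $\mu$ the next two lemmas are contained in \cite[\S\S2--3]{HL}.

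\begin{lem}\label{lem:hom}
Suppose that for each $Z$ the highest $\mu$-weight of $M|_Z$ is at most the lowest $\mu$-weight of $M'|_Z\otimes\det N_Z^+$. If equality never holds, then $\Hom^*(M,M')=0$. If it holds for exactly one $Z$, then, naturally and up to shift,
\[ \Hom^*(M,M')\cong\Hom^*_{[Z/T]}(M|_Z,M'|_Z\otimes\det N_Z^+). \]
\end{lem}
\begin{proof}
The local cohomology of $M^\vee\otimes M'$ along $S_Z$ is filtered by the cohomology of $(M^\vee\otimes M')|_Z\otimes\det N^+_Z\otimes\mathrm{Sym}^k(N_Z^+\oplus N_Z^{-\vee})$. Only $k=0$ can contribute invariants.
\end{proof}

\begin{lem}\label{lem:window}
Given $e\in\Db([Z/T])$ and real numbers $t_{Z'}$, there is a unique extension to $P$ of the push-forward of $\pi^*e$ from the complement of the later strata, whose $\mu$-weights on each later $Z'$ lie in $(t_{Z'}-\eta_{Z'},t_{Z'}]$. If $e$ runs over generators for every $Z$, these extensions generate $\D$.
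\end{lem}
\begin{proof}
Add one stratum $i:S_{Z'}\to P$ at a time and take any extension $M$. If $F$ is the highest, respectively lowest, weight part of $M|_{Z'}$, adjunction gives a map
\[ M\to i_*\pi^*F,\qquad\text{respectively}\qquad i_*\pi^*(F\otimes\det N^+_{Z'})[-\mathrm{rk}\,N_{Z'}^+]\to M. \]
Taking the cone replaces this weight by weights which are further in, by at most $\eta_{Z'}$ and at least a fixed amount. So finitely many cones reach the window. Uniqueness follows from the proof of Lemma~\ref{lem:hom}, and generation from induction on supports.
\end{proof}

\begin{lem}\label{lem:face}
Let $C$ have weight $\alpha$ at $p$, and let $\mu\ne0$ satisfy $\alpha(\mu)=0$. Then either $\max\mu(\wt_pM)\le\max\mu(\wt_{p'}M)$, or the first maximum is attained at two weights differing by a positive integer multiple of $\alpha$.
\end{lem}
\begin{proof}
The complex $M|_C$ is a sum of shifted line bundles and indecomposable torsion sheaves, each of a single $\mu$-weight. If a line bundle attains the maximum at $p$, the first alternative holds. If a torsion sheaf does, the second holds.
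\end{proof}

\subsection{The objects}
Near a ramification point of $\tS$ over the shell, let $\iota$ be the covering involution. Then $u-\iota^*u$ vanishes to order exactly three on the ramification curve. Let $\widehat\Sigma$ be the real oriented blow-up along this curve. A \emph{fiber} over $\lambda$ consists of all unramified points over $\lambda$, together with any one pair $\{a,\iota a\}\subset\widehat\Sigma$ above each ramified point. For $a\ne b$ in a fiber, write $a>_\psi b$ if $h_\psi(u_a-u_b)>0$. For a pair above a ramified point, we use the limiting direction of $u_a-u_b$.

\begin{prop}\label{prop:system}
For $R\gg0$ there is an open set of \emph{good} pairs $(\lambda,\phi)$, with $\lambda$ in the shell. It is $\pi$-periodic in $\phi$, and its complement has measure less than $\pi/4$ in each $\{\lambda\}\times[0,\pi]$. For $a\in\widehat\Sigma$ with $(\lambda(a),\phi)$ good there are objects $E^\phi_a\in\D$, defined up to shift, with these properties.
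\begin{enumerate}
\item[(a)] Translating $a$ by $\chi$, $\phi$ by $2\pi$, or $w$ by $2\pi i$ tensors $E_a^\phi$ with $\chi$, $\omega_P$, or $\cL$.
\item[(b)] The objects $E_a^{\phi\pm\eps}$ are independent of small $\eps>0$, and are the only values of $E$ near $(a,\phi)$.
\item[(c)] Let $0<\phi'-\phi<2\pi$. Then $\Hom^*(E_a^\phi,E_a^{\phi'})$ is one-dimensional. If $a\ne b$ lie in a fiber and $\Hom^*(E_a^\phi,E_b^{\phi'})\ne0$, then $a>_\psi b$ for all $\psi$ in
\[ I=(\phi,\phi+\pi)\cap(\phi'-\pi,\phi'). \]
\item[(d)] For each fiber and all but countably many good $\phi$, the $E^\phi_b$ generate $\D$.
\end{enumerate}
\end{prop}

\begin{cor}\label{cor:expand}
For each fiber and all but countably many good $\phi$, every $M\in\D$ has a finite filtration whose factors are shifts of the objects $\Hom^*(M,E_b^{\phi+\pi})^\vee\otimes E_b^\phi$.
\end{cor}
\begin{proof}
By (b), we may assume each object is constant near $\phi$. Then (c) with $\phi'=\phi+\eps$ shows that the $E_b^\phi$ form an exceptional collection. Applying (c) with $\phi'=\phi+\pi$ and varying $\phi$ shows that the $E_b^{\phi+\pi}$ are dual to it, since $a>_\psi b$ cannot hold on an interval longer than $\pi$.
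\end{proof}

The rest of this section proves the proposition. We use different constructions in overlapping closed regions and check that they agree. A pair is good if it is good for every region containing $\lambda$. Each construction discards a $\pi$-periodic set of angles of arbitrarily small measure, and (a) is immediate in each.

\subsection{Away from the walls}\label{sec:away}
Put $\mu_\psi=\re(2\pi ie^{-i\psi}\lambda)\in\ft_\R$ and
\[ h_p(M,\psi)=\max_{\chi\in\wt_pM}h_\psi(\Phi_p^\psi+2\pi i\chi),\qquad h(M,\psi)=\max_ph_p(M,\psi). \]
The difference $\Phi_p^{\psi+\pi}-\Phi_p^\psi$ is $2\pi i$ times the weight of $\det N_p^+$ for $\mu_\psi$. So the hypothesis of Lemma~\ref{lem:hom} reads
\begin{equation}\label{eq:dual}
h_p(M,\psi)+h_p(M',\psi+\pi)\le0.
\end{equation}

\begin{lem}\label{lem:convex}
If the inequalities of Corollary~\ref{cor:edge} hold at $\lambda$, then $h(M,\psi)$ is convex.
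\end{lem}
\begin{proof}
By continuity we may assume that $\lambda$ is not a multiple of a real vector. Then $\mu_\psi\ne0$, and the cuts at each $p$ are distinct. Away from cuts $h_p$ is convex. Near a cut for $\alpha$ it equals
\[ \max\mu_\psi(\wt_pM)+\min(0,\alpha(\mu_\psi))+h_\psi(\text{constant}). \]
Apply Lemma~\ref{lem:face} at the cut. In the first alternative $h_p<h_{p'}$, so $p$ does not contribute to $h$. In the second, the corner of the first term outweighs that of the second, so $h_p$ is convex there.
\end{proof}

\begin{lem}\label{lem:stab}
Under the same assumption, the following holds for all but countably many $\phi$. For each point $a$, with $u_a=\Phi_p^\phi+2\pi i\chi$, there is an object $E$, unique up to shift, such that $E|_p$ is a shift of $\chi\otimes\bigoplus_k\bigwedge^kN_p^{+\vee}[k]$ and
\begin{equation}\label{eq:strict}
h_{p'}(E,\psi)<h_p(E,\psi)=h_\psi(u_a)\qquad(p'\ne p,\ \phi\le\psi\le\phi+\pi).
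\end{equation}
\end{lem}
\begin{proof}
Lemma~\ref{lem:window} for $\mu_\phi$ gives $E$ with this fiber and with $h_{p'}(E,\psi)\le h_\psi(u_a)$ at both endpoints, strictly at $\phi+\pi$. The equality in \eqref{eq:strict} holds because the cuts in the interval are those of the weights of $N_p^+$. At each of them the top weight drops by $\alpha$ while the branch gains $2\pi i\alpha$. Thus $h(E,\psi)=h_\psi(u_a)$ at $\phi$ and near $\phi+\pi$, and hence in between by convexity.

Now add $i\eps e^{i\phi}$ to every $\Phi_{p'}$ with $p'\ne p$. This preserves the inequalities of Corollary~\ref{cor:edge} and the values at the endpoints, so the same argument gives \eqref{eq:strict} in the open interval. Equality at $\phi$ would then give a point $b$ with $u_b\ne u_a$ and $h_\phi(u_b-u_a)=0$. This excludes countably many $\phi$.

Let $E'$ be another such object. By Lemma~\ref{lem:hom} there is a map from $E$ to a shift of $E'$ which is an isomorphism on the lowest weight at $p$. Its cone $K$ has $h(K,\phi)+h(K,\phi+\pi)<0$. So $\Hom(K,K)=0$.
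\end{proof}

At distance at least $R^{-2}$ from the walls, we take these objects as $E_a^\phi$. A pair is good if they exist for $\phi$ and $\phi+\pi$. Since \eqref{eq:strict} is open, they are locally constant. Property (c) follows from \eqref{eq:dual} and \eqref{eq:strict} for general $\psi\in I$, and (d) from Lemma~\ref{lem:window}.

\subsection{The projective line}
Next we construct objects $e^\phi_a\in\Db([C/T])$ satisfying (b)--(d), for the points $a$ over $\Sigma_C$. We fix the branches $\log\alpha_i$. Increasing one by $2\pi i$ will twist all the objects by the inverse of the corresponding normal line bundle. We will also have
\begin{equation}\label{eq:size}
\text{if $\ell(a)=O(R)$, then all weights of the object attached to $a$ are $O(R)$.}
\end{equation}

For $|x|\ge C_0|q_C|^{1/2}$, apply \S\ref{sec:away} to $C$ with the functions $\Phi_p,\Phi_{p'}$. Discard the angles near $\arg x+\pi\Z$. Then \eqref{eq:size} holds because $\Phi_p-\Phi_{p'}=O(R|x|)$.

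For $|x|\le2C_0|q_C|^{1/2}$ we use thimbles. It suffices to treat the component in Lemma~\ref{lem:wall}, since its other translates give weights in other cosets of $\Z\alpha$. Its points over $\lambda$ are the critical points of $f(s)=xs-g(s)$. After translating $s$ by $\frac12\log q_C$, subtracting a constant and dividing by $q_C^{1/2}$, this function becomes
\[ x's-2\cosh s+o(1),\qquad|x'|\le2C_0, \]
on any fixed vertical strip. Cut off the error term outside a wide strip. The \emph{thimble} of $a$ is the arc through $a$ which $f$ maps to the ray $f(a)-ie^{i\phi}\R_{\ge0}$.

For the limit function these are Debye's contours \cite[\S8.6]{Wat}. If no two distinct critical values differ by a real multiple of $ie^{i\phi}$, they meet no other critical point. Each end tends to one of the directions
\[ \re s=+\infty,\ \ \im s=\phi+\tfrac\pi2+2\pi j,\qquad\text{or}\qquad\re s=-\infty,\ \ \im(\log q_C-s)=\phi+\tfrac\pi2+2\pi k, \]
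in the original coordinate. This persists under small perturbation. Near a degenerate critical point there are three outgoing paths, and a thimble uses two of them as for the Airy function. When it hits $\iota a$ we let it turn left. So the ends are defined on $\widehat\Sigma$ and satisfy (b). By compactness, for $R\gg0$ we need only discard angles of small measure.

Label the ends above by the weight $j\alpha$ at $p$ and the weight $-k\alpha$ at $p'$. Let $e_a^\phi$ be the indecomposable sheaf whose two weights label the ends of the thimble. It is a line bundle $\cO(j,k)$ if they are on opposite sides, and a torsion sheaf otherwise. The bundle $\cO(j,k)$ has invariant cohomology exactly when $j,k\ge0$ or $j,k<0$, and the torsion sheaves are cones of maps between such bundles. It follows that $\Hom^*(e_a^\phi,e_b^{\phi'})$ has dimension one if the ends of the two thimbles interlace, and vanishes otherwise.

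Two thimbles of the same point cross exactly once. Thimbles of distinct critical points meet only if their rays meet and $u_a\ne u_b$, and then $a>_\psi b$ on $I$. Points above a ramified point are handled by passing to the limit. This proves (c). By Morse theory the thimbles connect all the ends, and joining arcs at a common end is taking a cone. This proves (d).

In the overlap, take $C_0$ large and say $\alpha(\mu_\phi)>0$. The thimbles of the sheets over $p$ are then close to Hankel's contour for the Gamma function. So both constructions attach to them the same twists of $\cO_p$, and likewise for $p'$ at the angle $\phi+\pi$. By (c), these determine the weights at $p$ and at $p'$ of the remaining objects. Hence the constructions agree.

\subsection{Near a wall}
Suppose $\lambda=\zeta\xi+x\xi'$ is within $2R^{-2}$ of a wall. For each component $Z$ of $P^\xi$, let $\Psi_Z^\psi$ be the value at $\zeta\xi$ of $\Phi^\psi_p-F_p$ for $p\in Z$, with $0\log0=0$. Define $\mu_\psi$ and $h_Z(M,\psi)$ as in \S\ref{sec:away}, with $\zeta\xi$ and $\Psi^\psi_Z$ in place of $\lambda$ and $\Phi_p^\psi$. A point $a$ over $\Sigma_Z$ has an approximate value $\bar u_a\in\Psi^\psi_Z+2\pi i\zeta\Z$. By Lemma~\ref{lem:wall}, $u_a=\bar u_a+o(1)$ whenever $\ell(a)=O(R)$.

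Discard the angles near $\arg\zeta+\pi\Z$, and those discarded for the curves in $P^\xi$. Choose the sign of $\xi$ so that $\mu_\phi$ is a positive multiple of it, and compute $c_Z$ with $\xi$. Then $\Psi_Z=Rc_Z\zeta+O(1)$. So for $a,b$ over components with different $c_Z$, the ratio $h_\phi(\bar u_a-\bar u_b)/h_\phi(2\pi i\zeta)$ is, modulo $\Z$, an affine function of $\cot(\phi-\arg\zeta)$ with large slope. After discarding angles of small measure we have $|h_\phi(\bar u_a-\bar u_b)|\ge\eps$ for all such pairs, with $\eps$ independent of $R$. We may also assume $|h_\phi(2\pi i\zeta)|\ge\eps$.

If $Z$ is a curve, form $e_a^\phi$ with the branch $\Psi_Z^\phi$. If $Z$ is a point, let $e_a^\phi$ be the corresponding character. Define $E=E_a^\phi$ by Lemma~\ref{lem:window}, with the windows for which $h_{Z'}(E,\psi)\le h_\psi(\bar u_a)$ at $\psi=\phi,\phi+\pi$. These windows are locally constant, so (b) and (d) hold. We claim
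\begin{equation}\label{eq:block}
h_{Z'}(E,\psi)+\eps\le h_Z(E,\psi)=h_\psi(\bar u_a)\qquad(Z'\ne Z,\ \phi\le\psi\le\phi+\pi).
\end{equation}
The equality holds as before, and the inequality holds at the endpoints by construction. The only cut is $\arg\zeta+\pi$. There $h_{Z'}=-Rc_{Z'}|\zeta|+O(1)$ for every $Z'$ in the support, and $c_{Z'}>c_Z$. Convexity on the two subintervals proves the claim.

Next, $E$ satisfies \eqref{eq:size}. Its $\xi$-weights are $O(R)$ by construction. Let $p$ lie on a later $Z'$. For each weight $\alpha$ of $N_{Z'}^+$ at $p$, apply Lemma~\ref{lem:face} to the vector $\mu\in\pm\xi'+\R\xi$ which kills $\alpha$, for a fixed sign. If the second alternative always held, the convex hull of $\wt_pE$ would have distinct edges on one side of total $\xi$-length at least $\eta_{Z'}$. The window forbids this. So $\max\pm\xi'(\wt_pE)$ exceeds by at most $O(R)$ the same maximum at a point of an earlier stratum, and we conclude by induction.

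We now prove (c). Suppose $\Hom^*(E_a^\phi,E_b^{\phi'})\ne0$, and translate so that $\ell(a)=O(R)$. By \eqref{eq:size} and Lemma~\ref{lem:hom}, also $\ell(b)=O(R)$. Suppose first that $a$ and $b$ have different $Z$ or different $\bar u$. Then Lemma~\ref{lem:hom} and \eqref{eq:block} give $h_\psi(\bar u_a-\bar u_b)\ge\eps$ at the ends of $I$, hence on $I$. So $a>_\psi b$. If they have the same $Z$ and the same $\bar u$, apply Lemma~\ref{lem:hom} for general $\psi\in I$. The top weight part of $E_a^\phi|_Z$ is $e_a^\phi$ formed with the branch $\Psi^\psi_Z$. The bottom part of $E_b^{\phi'}|_Z\otimes\det N_Z^+$ is $e_b^{\phi'}$ formed with the same branch. So we are reduced to (c) on $Z$.

Finally, at distance between $R^{-2}$ and $2R^{-2}$ from the wall, $E$ satisfies \eqref{eq:strict} at the endpoints. On $Z$ this holds because it does for $e_a^\phi$, and elsewhere it follows from \eqref{eq:block} and \eqref{eq:size}. So $E$ is the object of Lemma~\ref{lem:stab}. This proves Proposition~\ref{prop:system}. \qed

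\section{Filling in the ball}

\subsection{A finite model}
The fibers of $\tS$ are infinite, so we cannot yet mutate. We now bend them into finite sets. Choose a basis $k_1,k_2$ of cocharacters such that $k_1$ lies on no wall and the $D_p(k_1)$ are distinct. We take the norm on $\ft$ for which it is orthonormal. Fix $R$. For $N\gg0$ define on $\tS$
\[ \nu_j=\lambda_je^{\ell(k_j)/N},\qquad v=W-N(\lambda_1+\lambda_2). \]
The map $\nu:\tS/N\Lambda\to\C^2$ is finite, because the $S_k$ have polynomial growth. It is equivariant, with $\Lambda$ acting on $\C^2$ by roots of unity. The finite sets $V_\nu$ of values of $v$ on its fibers vary continuously, and $V_0=-\Spec(c_1\star_\tau)$.

As $N\to\infty$, on compact subsets of $\tS$ we have
\begin{equation}\label{eq:limit}
\nu\to\lambda,\qquad v+N(\nu_1+\nu_2)\to u.
\end{equation}
Over the shell, choose $\Lambda$-equivariant diffeomorphisms $\kappa$ which tend smoothly to the identity and carry the ramification curve of $\nu$ to that of $\lambda$. We take them to be the identity away from the walls, and continuous and periodic in $w$.

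Consider triples $(\lambda,\phi,\psi)$ with $(\lambda,\phi)$ good and $|\phi-\psi|<\pi/2$. Choose sets $K\subset\mathrm{int}\,K'$ of such triples, compact modulo $2\pi$. We require that for all $\psi$ and $\frac23\le|\lambda|\le\frac32$, the interior of $K$ contains triples with $\phi<\psi-\pi/4$ and with $\phi>\psi+\pi/4$.

Fix $\psi$ and a point $\nu$ off the branch locus, with $\frac34\le|\nu|\le\frac54$. For each $a\in\tS$ over $\nu$, choose a triple in $K$ of each kind over $\lambda(\kappa a)$, invariantly under $N\Lambda$. Let $A_a$ and $B_a$ be the resulting objects $E^\phi_{\kappa a}$. Put $r_a=h_{\psi+\pi/2}(v_a)$. Call $E_{\kappa a}^\phi$ \emph{allowed} at $a$ if its triple lies in $K'$. Let $\mathcal R_{<r}$ be the thick subcategory generated by all allowed objects with $r_a<r$.

\begin{lem}\label{lem:frame}
For $N\gg0$ the following hold, for all $\nu$, $\psi$ and all choices.
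\begin{enumerate}
\item $\Hom^*(A_a,B_a)$ is one-dimensional. If $a\ne b$ and $h_\psi(v_a)\le h_\psi(v_b)$, then $\Hom^*(A_a,B_b)=0$.
\item Modulo $\mathcal R_{<r_a}$, every object allowed at $a$ is isomorphic to shifts of $A_a$ and of $B_a$.
\item The allowed objects generate $\D$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a sequence of counterexamples with $N\to\infty$. Translating by $\Lambda$, we may keep $a$ in a compact set. Pass to a subsequence along which $w$, $\nu$ and the angles converge, and the $\kappa$-images of the points over $\nu$ converge on compact sets to a fiber of $\widehat\Sigma$. By Proposition~\ref{prop:system}(b), we may assume that the objects in question are constant and are attached to limit points, at general angles arbitrarily near the limit angles.

If two limit points satisfy $a>_{\psi'}b$, then $h_{\psi'}(v_a-v_b)>0$ for large $N$. This is clear from \eqref{eq:limit} unless the points collide. In that case, $dv=-N\sum e^{-\ell(k_j)/N}d\nu_j$ shows that $v_a-v_b$ vanishes to third order on the ramification curve of $\nu$. So its direction converges to the limiting direction of $u_a-u_b$.

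For (1), there are finitely many objects up to twist, so a non-zero Hom keeps $b$ in a compact set too. Now Proposition~\ref{prop:system}(c) applies. For (2), expand the allowed object by Corollary~\ref{cor:expand}, at the angle of $A_a$ or $B_a$. By (c), the factor at $a$ occurs once, and the others have $a>_{\psi+\pi/2}b$. These finitely many objects are allowed for large $N$, since $K\subset\mathrm{int}\,K'$. For (3), finitely many objects generate $\D$ up to twist. If a twist of one is missed, translate the twist away and expand that object in the same manner.
\end{proof}

Two families with a triangular pairing are also the starting point of Samokhin and van der Kallen \cite{SvdK}.

\begin{prop}\label{prop:shell}
The thick subcategories $\A^\psi_{\le t}=\langle A_a:h_\psi(v_a)\le t\rangle$ do not depend on the choice of triples. They form a continuous family of Stokes filtrations with exponents $V_\nu$. The group $K_0(\A^\psi_{\le t})$ is spanned by these $A_a$.
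\end{prop}
\begin{proof}
By Lemma~\ref{lem:frame}(2) and induction on $r$, the category $\mathcal R_{<r}$ is generated by choosing either $A_a$ or $B_a$ for each $a$ with $r_a<r$. So (1) and (3) give $\D=\langle\mathcal B_{>t},\A_{\le t}\rangle$, where $\mathcal B_{>t}$ is generated by the $B_b$ of height greater than $t$. The two families were chosen independently, so neither subcategory depends on the choices.

Let $\pi$ be the projection to the middle term of $\langle\mathcal B_{>t},\A_{\le t}\cap\mathcal B_{\ge t},\A_{<t}\rangle$. For $a,b$ of height $t$ we have $\Hom^*(\pi A_a,\pi B_b)=\Hom^*(A_a,B_b)$. Hence $\Hom^*(\pi A_a,\pi(-))$ vanishes on $\mathcal R_{<r_a}$. By (2), for $r_b\le r_a$ the space $\Hom^*(\pi A_a,\pi A_b)$ is a shift of $\Hom^*(A_a,B_b)$.

Thus the $\pi A_a$, over all heights, form a full exceptional collection ordered by $h_{\psi-\eps}(v_a)$. Those with a given value of $v$ are mutually orthogonal. They generate an admissible subcategory, since any object has Homs with only finitely many of them. If the triples are chosen generally in the interior of $K$, the same $A_a$ serve for nearby $\nu$, $w$ and $\psi$. This gives \eqref{eq:stokes} and continuity. The last claim follows by induction on $t$.
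\end{proof}

\subsection{The extension}
\begin{lem}\label{lem:hartogs}
Let $\mathbb B\subset\C^2$ be the closed unit ball and $\Delta$ an algebraic curve. Then $\pi_1(\{\frac34<|\nu|\le1\}\setminus\Delta)\to\pi_1(\mathbb B\setminus\Delta)$ is surjective.
\end{lem}
\begin{proof}
Let $f$ be an equation of $\Delta$ with $|f|\le1$ on $\mathbb B$, and put $m=|\nu|^2+\eps\log|f|$. Its superlevel sets are compact and disjoint from $\Delta$. For small $\eps$ it has no critical value $\le\frac34$ on $\partial\mathbb B$, because $|f|^2$ has finitely many critical values there. It is strictly plurisubharmonic, so after a perturbation its critical points have index at most two. Hence $\mathbb B\setminus\Delta$ is obtained from $\{m\ge\frac34\}$ by attaching cells of dimension at least two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:P}(1)]
Let $\Delta$ be a hypersurface in the space of $(w,\nu)$, algebraic in $\nu$, which contains the branch locus and the locus where $V_\nu$ drops in cardinality. For $w$ outside a discrete set, its slice is a curve. Proposition~\ref{prop:shell} gives a section, near the sphere, of the covering space of Lemma~\ref{lem:braid}(2). By Lemma~\ref{lem:hartogs} it extends uniquely to $\mathbb B\setminus\Delta$, and by path lifting it is continuous in $w$. By Lemma~\ref{lem:braid}(3) it extends over $\Delta$. Equivariance under $\Lambda$ and under $w\mapsto w+2\pi i$ holds near the sphere by Proposition~\ref{prop:system}(a), and hence everywhere. Now take $\nu=0$.
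\end{proof}

\section{Analyzing the central charges}

We compare the filtrations with growth along the disc $\nu=(\nu_1,0)$, using a Fourier transform in the equivariant parameter in the spirit of \cite{Iri2}. Write $\nu$ for $\nu_1$. Fix $c$ with $|c|\le1$, and regard $\cZ_M$ as a function of $(\zeta,z)$ through $\lambda=\zeta k_1+zc$.

\subsection{The transform}
\begin{lem}\label{lem:crude}
For small $z$ of bounded argument, $|z|\log|\cZ_M(\gamma)|\le C(1+|\zeta|)\log(2+|\zeta|)$, with $C$ independent of $c$.
\end{lem}
\begin{proof}
Since $\cZ_M$ is entire, the maximum principle lets us assume that $|\zeta|\ge1$ and that the numbers $\alpha/z$ and $(D_p-D_{p'})/z$ are bounded away from $\Z$. Stirling's formula then handles the Gamma factors. Expand $J_p$ in the variable $y$ of Lemma~\ref{lem:wkb}. In the fixed point basis, the quantum corrections to $D$ are polynomial in $y$ and bounded, as they have non-positive degree in $\lambda$. By (Z1), the $n$th coefficient is at most $C/(|z|d_n)$ times the largest of a fixed number of preceding ones. Here $d_n$ is one plus the distance from $n$ to the finite set $\{(D_p-D_{p'})/z\}$. All but $O(1/|z|)$ of these factors are less than $\frac12$, and those exceeding $1$ have product $e^{O(1/|z|)}$. So $J_p=e^{O(1/|z|)}$.
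\end{proof}

For $N\gg0$ we can therefore define an entire function of $\nu$ by
\begin{align*}
I_M(\gamma)&=\sum_{n\ge0}\frac{(-N\nu/z)^n}{n!}\,\cZ_M(\gamma)\big|_{\zeta=-nz/N}\\
&=\frac N{2\pi iz}\int\Gamma(N\zeta/z)\,(N\nu/z)^{-N\zeta/z}\,\cZ_M(\gamma)\,d\zeta,
\end{align*}
where the contour surrounds the poles. Twisting $M$ by a character rotates $\nu$ accordingly and multiplies $I_M$ by a constant. So one $N$ serves for all $M$. Let $\gamma_i$ be a homogeneous basis of $H_T^*(P)$, and let $\mathbf I_M$ be the vector of all $I_M(\zeta^j\gamma_i)$ with $j<N$.

\begin{lem}\label{lem:ode}
The function $\gr_\psi\mathbf I_M$ is convex in $\psi$, continuous in $\nu\ne0$, and takes values in $h_\psi(V_\nu)\cup\{-\infty\}$.
\end{lem}
\begin{proof}
Put $\Pi=\prod_{j=0}^{N-1}(\zeta+jz/N)$. The series and (Z1), (Z2) give
\begin{gather*}
I_M(\Pi\gamma)=\nu^NI_M(\mathbb S_{-k_1}\gamma),\qquad z\nu\partial_\nu I_M(\gamma)=-NI_M(\zeta\gamma),\\
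z^2\partial_zI_M(\gamma)=I_M\big((c_1{\star}+N\zeta+z\deg\gamma)\gamma\big).
\end{gather*}
For large $N$ the first identity lowers the degree in $\zeta$. It expresses every $I_M(\gamma)$ through $\mathbf I_M$, with coefficients polynomial in $\nu$ and $z$. At $z=0$ this is reduction modulo $\zeta^NS_{k_1}=\nu^N$. So the other two identities are linear systems for $\mathbf I_M$, and the leading matrix of the last has eigenvalues $-V_\nu$. Gronwall's inequality gives continuity and exponential type. Perron's theorem on asymptotically constant systems gives the possible values.
\end{proof}

\subsection{The comparison}
Say that $\nu$ is \emph{tame} if $\gr_\psi\mathbf I_M\le t$ for all $\psi$, $t$ and $M\in\A^\psi_{\le t}$ at $\nu$.

\begin{lem}\label{lem:saddle}
For $N\gg0$, every $\nu$ with $|\nu|=1$ is tame.
\end{lem}
\begin{proof}
By Proposition~\ref{prop:shell}, it suffices to show $\gr_\psi\mathbf I_M\le h_\psi(v_a)$ for $M=A_a=E_a^\phi$. Translating $a$ and $\psi$, we may assume that $M$ lies in a finite set independent of $N$, and that $\zeta(a)=\nu+O(1/N)$. Since $\phi+\pi/4<\psi<\phi+\pi/2$, convexity lets us replace $\psi$ by angles in $(\phi,\phi+\pi)$ for which $\vartheta=\arg(\nu/z)\in(-\pi,\pi)$ is at distance at least $\pi/10$ from $\frac\pi2\Z$.

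Put $f(\zeta)=\zeta\log(\zeta/\nu)-\zeta$, with arguments in $(\psi-\pi,\psi+\pi)$. By Stirling's formula, Lemma~\ref{lem:wkb} and \eqref{eq:strict}, the integrand has growth at most $h_\psi(Nf+u)$ on a fixed neighborhood of $\nu$, where $u$ is taken on the sheet of $a$. The function $Nf+u$ has a critical point at $\zeta(a)$, with value $v_a$.

There is a contour on which $h_\psi(f)$ has a unique, non-degenerate maximum at $\nu$ and decays like $-|\zeta|\log|\zeta|$. To describe it, rotate so that $\psi=0$, and use
\[ \re f(re^{i\beta})=r\big((\log r-1)\cos\beta-(\beta-\vartheta)\sin\beta\big). \]
If $|\vartheta|<\pi/2$, take the right unit half-circle. Continue each end far along the imaginary axis, then along an arc, and then along the ray $\beta=\pm3\pi/4$. If $\vartheta>\pi/2$, come in along the ray through $\nu$, pass just to the right of $0$, and leave along the negative imaginary axis as before. The remaining case is symmetric.

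Move this contour by $O(1/N)$ so that it passes through $\zeta(a)$. Near $\nu$ the maximum of $h_\psi(Nf+u)$ is then $h_\psi(v_a)$. Elsewhere the integrand is smaller for large $N$, by Lemma~\ref{lem:crude}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:P}(2)]
For $M\ne0$, the least $t$ with $M\in\A^\psi_{\le t}$ is continuous in $\nu$. So tameness is closed on $0<|\nu|\le1$, by Lemma~\ref{lem:ode}. We show that it is open away from the finitely many $\nu$ where $V_\nu$ drops in cardinality.

Let $\nu$ be tame, and let $\phi<\phi'<\phi+\pi$ be generic for $V_\nu$. For $M\in\A^\phi_v$ we have $\gr_\psi\mathbf I_M\le h_\psi(v)$ at $\psi=\phi,\phi'$. By Lemma~\ref{lem:ode}, this persists as $\nu$ moves while both angles stay generic. By convexity it then holds on $[\phi,\phi']$. The categories $\A_v^\phi$ stay constant and generate the filtrations on this interval. Finitely many such intervals and their translates by $2\pi\Z$ cover $\R$, which proves openness.

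By Lemma~\ref{lem:saddle}, all $\nu\ne0$ are tame. The functions $|z|\log\|\mathbf I_M\|$ are subharmonic in $\nu$ and uniformly bounded above. So the mean value inequality on small circles and Fatou's lemma show that $\nu=0$ is tame. There $I_M(\gamma)=\cZ_M(\gamma)(zc,z)$.
\end{proof}

\section{The zero locus}\label{sec:zero}

We now prove Theorem~\ref{thm:main}. Let $U$ be the total space of $\E^\vee$, and let $P=\mathbb P(\E^\vee\oplus\cO)\supset U$ be the bundle of lines. Put $B=H^0(Y,\E)$, and let $\X\subset Y\times B$ be the universal zero locus. It is the total space of $\ker(B\otimes\cO\to\E)$, with zero section $j:Y\to\X$. The variety $X$ is a fiber of $\X\to B$ along which this map is smooth.

\subsection{The torus action}
The line bundle $\cL=\cO(P\setminus U)$ is pulled back from $\cO(1)$ along $P\to\mathbb P(B^\vee\oplus\C)$. Since $-K_P=(\mathrm{rk}\,\E+1)\cL-K_Y-\det\E$, the variety $P$ is Fano. The maximal torus acting on $Y$ acts on $P$, as does the torus scaling the summands of $\E$. Let $T=\gm^2$ map generally to their product.

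The tangent weights on $P$ are those of $Y$ and the differences between a fixed weight of $\E^\vee\oplus\cO$ and the others. They are pairwise independent. Indeed, the scaling separates distinct summands. The weights of a minuscule summand are distinct and lie on a sphere, so no three are collinear. Their differences lie in the span of the Levi roots, which contains no tangent weight of $Y$. For $D$ we take $c_1(\cL)$ plus a large multiple of an ample class from $Y$. So Theorem~\ref{thm:P} applies. If $\E=0$, it gives the conjecture on taking $c=0$ and arguing as at the end of \S\ref{sec:end}. Assume $\E\ne0$.

Let $\cH=A^T_*(\X\times_B\X)_\C$. It is an algebra under convolution and acts on $H_T^*(\X)$. Forgetting $T$ and restricting to the fiber $X\times X$ gives a homomorphism $\cH\to\mathrm{End}\,H^*(X)$.

\begin{lem}\label{lem:free}
The $\C[\ft]$-module $\cH$ is free, and $\cH\to\mathrm{End}\,H_T^*(\X)$ is an isomorphism after inverting finitely many characters.
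\end{lem}
\begin{proof}
The second claim is the localization theorem, as $\X^T=Y^T$. If $Y$ is a flag variety, $\X\times_B\X$ is a vector bundle over each diagonal orbit in $Y\times Y$. So it has an invariant affine paving. If $Y$ is toric, ample line bundles are very ample, and it is a vector bundle over the diagonal and over its complement. Both have free Chow groups, because push-forward along the diagonal is split injective. The excision sequence is exact on the left by localization.
\end{proof}

\subsection{The decomposition}
Put $\tau=-\pi ic_1(\E)+wc_1(\cL)$. As $\re w\to-\infty$, the set $-\Spec(c_1(P)\star_\tau)$ tends to a finite set $V$. Perturb $\phi=\theta-\pi/2$ so that it is generic for $V$; this does not change the $H_u$. Choose $\eps>0$ less than half of every gap in $h_\phi(V)$ and in $h_\phi(\Spec(c_1(X)\star))$. Fix $\re w$ so negative that the exponents are within $\eps$ of $V$.

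Apply Theorem~\ref{thm:P} along this line, and group the components at the angle $\phi$ by the nearest $v\in V$. The resulting decomposition $\D=\langle\mathcal B_v\rangle$ does not depend on $\im w$. It is therefore invariant under $\otimes\cL$. For $M\in\mathcal B_v$,
\begin{equation}\label{eq:growth}
\gr_\psi\cZ_M(\gamma)(zc,z)\le h_\psi(v)+\eps\qquad(\psi=\phi,\ \phi+\pi).
\end{equation}

\begin{prop}\label{prop:transfer}
There is a semi-orthogonal decomposition $\Db(\X)=\langle\mathcal C_v\rangle$ with $T$-equivariant projection kernels supported on $\X\times_B\X$. It restricts to a decomposition $\Db(X)=\langle\mathcal C_{v,X}\rangle$. Moreover, $K_0^T(P)$ is spanned by objects $M\in\mathcal B_v$, $v\in V$, for which $[j_*(M|_Y)]\in K^T_0(\mathcal C_v)$.
\end{prop}
\begin{proof}
Being invariant under $\Lambda$, the $\mathcal B_v$ descend to $\Db(P)$. Being invariant under $\cL$, they are linear over $\mathbb P(B^\vee\oplus\C)$. A semi-orthogonal decomposition of $\Db(P)$ is preserved by connected groups \cite{KO}. So it lifts, with its base changes, to the equivariant categories \cite{Ela} for $T\times\gm$, where $\gm$ scales the fibers of $U$.

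Let $\mathcal W\subset U\times B$ be the zero divisor of the natural pairing. It is the Tor-independent base change of $P$ to the incidence quadric in $B^\vee\times B$. By \cite[Theorem 5.6]{Kuz} we get compatible decompositions of its bounded and perfect derived categories, and hence of their quotient. This quotient is
\[ \mathsf D_{\mathrm{sg}}([\mathcal W/T\times\gm])\cong\Db([\X/T]) \]
by \cite{Isi,Hir}. The equivalence pulls back from $\X$ to $U\times_Y\X$ and pushes forward to $\mathcal W$. Twisting by a character of $\gm$ corresponds to an even shift.

This defines the $\mathcal C_v$, which are $\Lambda$-invariant and $B$-linear. Their kernels and their restriction to $X$ are given by base change \cite{Kuz}. If $M\in\mathcal B_v$ is also $\gm$-equivariant, then $M|_U$ placed on $U\times\{0\}\subset\mathcal W$ lies in the $v$th component. Resolving it by bundles pulled back from $Y$ shows that its class is $[j_*(M|_Y)]$. Such $M$ span $K_0^T(P)$.
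\end{proof}

Formula \eqref{eq:Z} also defines central charges $\cZ^U$ and $\cZ^\X$, with Gromov--Witten invariants defined by localization. We take them at the K\"ahler parameters $-\pi ic_1(\E)$ and $0$, respectively.

\begin{lem}\label{lem:serre}
There is a constant $b$ such that, for $M\in\mathcal B_v$ and almost all small $c$,
\[ \gr_\psi\cZ^\X_{j_*(M|_Y)}(\gamma)(zc,z)\le h_\psi(v-b)+\eps\qquad(\psi=\phi,\ \phi+\pi). \]
\end{lem}
\begin{proof}
The term of $\cZ_M$ at $p$ is $e^{-w\cL_p(c)}$ times a power series in $e^w$, and the weight $\cL_p$ vanishes exactly for $p\in U$. Curves of $\cL$-degree zero which meet $U$ lie in $U$. So for general $c$, the function $\cZ^U_M$ is the constant term of $\cZ_M$. It is extracted by applying a polynomial in the shift $w\mapsto w+2\pi i$ and averaging over a period. By (Z1) and Gronwall's inequality, \eqref{eq:growth} is locally uniform in $w$. Hence it holds for $\cZ_M^U$.

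The fundamental solution of $\X$ is that of the theory of $Y$ twisted by the Euler class $e(\E)$, since $B$ is a constant bundle. The quantum Serre theorem \cite{CG}, in the form of \cite[Theorem 2.11]{IMM} and taken $T$-equivariantly, gives
\[ L^U(-\pi ic_1(\E),-z)^{-1}\circ e(\E)=e^{(b+\pi ic_1(\E))/z}\,e(\E)\circ L^\X(0,-z)^{-1}. \]
Here $b=\sum_{d\ne0}\mathrm{ev}_{1*}\big(e(\E_d')\cap[\overline M_{0,2}(Y,d)]^{\mathrm{vir}}\big)$, where $\E_d'$ is the bundle of sections of $\E$ along the curve which vanish at the second marking. The $d$th term has degree $1+(K_Y+\det\E)\cdot d\le0$, so $b$ is a constant.

A weight $\beta$ of $\ker(B\to\E_p)$ contributes to $\cZ^\X_{j_*(M|_Y)}$ the factor
\[ (1-e^{-2\pi i\beta/z})\,z^{\beta/z}\,\Gamma(\beta/z)=2\pi i\,z^{\beta/z}e^{-\pi i\beta/z}/\Gamma(1-\beta/z). \]
The product of these over the weights of $B$ does not depend on $p$. Using $\beta\,\Gamma(-\beta/z)=-z\,\Gamma(1-\beta/z)$ for the weights of $\E_p$, we find that $\cZ^\X_{j_*(M|_Y)}(\gamma)$ equals $e^{-b/z}\cZ_M^U(e(\E)\gamma)$, up to a constant and a power of $z$.
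\end{proof}

\subsection{The full cohomology}\label{sec:end}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Grothendieck--Riemann--Roch, the projection kernel of $\mathcal C_v$ defines an element $\pi_v$ of the completion $\widehat\cH$ at $0\in\ft$. It acts on Chern characters as the projection, and specializes to the projector onto $H^*(\mathcal C_{v,X})$. Stable maps to $\X$ lie in fibers over $B$. So the two-point descendant correspondences which make up $L^\X$ lie in $\cH$ as well. They specialize to those of $X$, by base change for virtual classes. Thus
\[ \Theta_v(z)=L^\X(-c_1\log z,1)\circ\widehat\Gamma_\X\circ\pi_v\ \in\ \widehat\cH. \]

As an endomorphism of $H_T^*(\X)$, this is holomorphic in the equivariant parameter $c$ on a fixed neighborhood of $0$. By Lemma~\ref{lem:free}, its coordinates in a basis of $\cH$ are meromorphic, with poles only on lines through $0$. They are also formal power series, so they are holomorphic. For almost all $c$, the classes $\Ch(j_*(M|_Y))$ of Proposition~\ref{prop:transfer} span the cohomology of $\X$. Those coming from $\mathcal B_{v'}$ with $v'\ne v$ are killed by $\pi_v$. So Lemma~\ref{lem:serre} gives
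\[ \gr_\psi\Theta_v\le h_\psi(v-b)+\eps\qquad(\psi=\phi,\ \phi+\pi) \]
for almost all $c$. In our coordinates, the functions $|z|\log\|\Theta_v\|$ are plurisubharmonic in $c$. They are locally uniformly bounded above, by the quantum differential equation and the maximum principle. By the mean value inequality and Fatou's lemma, the estimate holds at $c=0$.

Now specialize to $X$. Since $s_\gamma=z^{-\mathrm{Gr}}L(-c_1\log z,1)\gamma$, the same estimate holds for $s_\gamma$ whenever $\gamma\in\widehat\Gamma_X\cup H^*(\mathcal C_{v,X})$. If such a $\gamma$ has a non-zero component in $H_u$, the two values of $\psi$ give
\[ |h_\phi(u+v-b)|\le\eps. \]
By the choice of $\eps$, this matches each $v$ with at most one $u$, and each $u$ with at most one $v$. Both the $H_u$ and the $\widehat\Gamma_X\cup H^*(\mathcal C_{v,X})$ decompose $H^*(X)$. So every $u$ is matched, matched spaces are equal, and the remaining components have zero Hochschild homology. Merge each of the remaining components with an adjacent one, and call the results $\A_u$. The order is that of decreasing $h_\phi(-u)=\im(e^{-i\theta}u)$, as required.
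\end{proof}

\end{document}
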